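\documentclass[12pt]{amsart}
\usepackage{geometry,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}
\title[Manifolds with no $\cZ$-boundary]{Open manifolds that satisfy the Chapman--Siebenmann conditions but have no $\cZ$-boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1976, Chapman and Siebenmann found three conditions that characterize the $\cZ$-compactifiable Hilbert cube manifolds. It is a longstanding problem whether these conditions suffice for manifolds of finite dimension. We show that they do not. For every $n\geq4$ there is a contractible open $n$-manifold that satisfies all three conditions, and is even pseudo-collarable, but admits no $\cZ$-compactification.

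The obstruction lies in the fundamental group at infinity. Poincar\'e duality near a $\cZ$-boundary forces perfect kernels in that pro-group to be perfect at a uniform rate. A family of semidirect products modeled on the Baumslag--Gersten group violates every such rate.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A $\cZ$-compactification of a space adds a boundary that can be pushed off itself instantly. Examples include the boundary of a compact manifold and the visual boundary of a proper CAT(0) space. Bestvina \cite{Bes96} made this notion the basis of a general theory of group boundaries. In that theory one begins with a contractible space on which a group acts, and the first task is to $\cZ$-compactify it. This can be done by hand, as Guilbault, Healy and Pietsch \cite{GHP} do for groups $G\rtimes\Z$. It can also be done by a general existence theorem, as in \cite{Gui14}.

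The general theorem is due to Chapman and Siebenmann \cite{CS76}. A Hilbert cube manifold is $\cZ$-compactifiable if and only if it is inward tame and two obstructions, $\sigma_\infty$ and $\tau_\infty$, vanish. These conditions are necessary for finite-dimensional spaces too, and Chapman and Siebenmann asked about their sufficiency. Guilbault \cite{Gui01} gave a two-dimensional polyhedron for which they are not sufficient. For manifolds the problem has, to our knowledge, remained open; see \cite{Gui16,GG20}. Our main result settles it. Write $Q$ for the Hilbert cube.

\begin{theorem}\label{A}
For every $n\geq4$ there is a contractible smooth open $n$-manifold $M$ with the following properties.
\begin{enumerate}
\item $M$ is pseudo-collarable.
\item $M$ is inward tame and $\sigma_\infty(M)=\tau_\infty(M)=0$. Thus $M\times Q$ is $\cZ$-compactifiable.
\item $M$ admits no $\cZ$-compactification.
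\end{enumerate}
More generally, every compact connected orientable smooth $n$-manifold with connected nonempty boundary is homotopy equivalent to an open $n$-manifold satisfying (1)--(3).
\end{theorem}

For contractible manifolds the dimension bound is sharp: an inward tame contractible open $3$-manifold is $\R^3$, by \cite{Tuc74} and the Poincar\'e Conjecture.

The failure of (3) has a group-theoretic cause. Fix a free product $B=B_1*B_2$ of nontrivial finitely presented groups, and an element $t=b_1b_2$ with $1\neq b_i\in B_i$. For $k\geq1$ let
\begin{equation}\label{Gk}
G_k=\langle B,x\mid x=[\,t^kxt^{-k},x\,]\rangle ,
\end{equation}
where $[a,b]=aba^{-1}b^{-1}$. Killing $x$ gives a map $G_k\to B$ with perfect kernel. The relation does express $x$ as a commutator, but it uses a conjugate of $x$ that lies $k$ steps away along $\langle t\rangle$.

\begin{definition}\label{slow}
An inverse sequence of surjections $B=\Pi_0\leftarrow\Pi_1\leftarrow\cdots$ is \emph{slowly perfect} if each $\Pi_i\to B$ has perfect kernel and, for arbitrarily large $k$, some $\Pi_i\to B$ factors through a surjection $\Pi_i\to G_k$.
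\end{definition}

\begin{theorem}\label{B}
A one-ended orientable open topological manifold whose fundamental group at infinity is pro-isomorphic to a slowly perfect sequence has no $\cZ$-compactification.
\end{theorem}

Here is the idea. In the $B$-cover of the end of a $\cZ$-compactifiable manifold, duality shows that loops far out in the end bound surfaces that are also far out and are at most $L$ units larger. The constant $L$ does not depend on how far out we go. So each additional $L$ units of room gains one step in the derived series. In $G_k$, one step costs $2k$ units.

Several earlier results pointed toward a positive answer. Ferry \cite{Fer00} showed that an $n$-dimensional polyhedron satisfying the three conditions becomes $\cZ$-compactifiable after multiplication by $[0,1]^{2n+5}$. Gu and Guilbault \cite{GG20} showed that one interval suffices for manifolds of dimension at least $5$. Gu \cite{Gu22} gave $\cZ$-compactifiable manifolds that are not pseudo-collarable, and in \cite{Gu23} he studies when the interval factor can be removed. As we recall it, a version of \cite{Gu23} asserts that pseudo-collarable manifolds of dimension at least $6$ are $\cZ$-compactifiable. We have not been able to check the current wording of that preprint. By Theorem \ref{A}, any such assertion needs a further hypothesis.

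We borrow a number of ideas. Bounding the tracks of a homotopy in an infinite cover is standard in controlled topology and is in the spirit of \cite{Gui01}. The use of duality to study $\cZ$-boundaries of manifolds goes back to \cite{Bes96,AG99}. Guilbault and Tinsley \cite{GT03} used duality to constrain inward tame ends, and built ends from chains of Baumslag--Solitar relations. The relation in \eqref{Gk} comes from Baumslag's group \cite{Bau69}, which also appears in the work of Daverman and Tinsley on laminations \cite{DT86}. Our cobordisms are of Mazur's type \cite{Maz61}. The new ingredient is the rate $L$ and its use as an obstruction.

Section \ref{s:back} contains background. Section \ref{s:groups} analyzes the groups $G_k$, and Section \ref{s:cob} realizes their defining relations by cobordisms. Section \ref{s:dual} establishes the uniform rate. The two theorems are proved in Section \ref{s:proof}. Applications and questions follow, and an appendix describes the simplest example informally.

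\section{Background}\label{s:back}

An \emph{open} manifold is noncompact and has empty boundary. Homology has integer coefficients unless others are shown, and $I=[0,1]$.

\subsection{$\cZ$-compactifications}
A compactification $\ol M=M\sqcup Z$ is a \emph{$\cZ$-compactification} if there is a homotopy $H:\ol M\times I\to\ol M$ with $H_0=\mathrm{id}$ and $H_s(\ol M)\subseteq M$ for all $s>0$. When $M$ is a manifold, $\ol M$ is a compact metrizable ANR, and $O-Z\hookrightarrow O$ is a homotopy equivalence for each open $O\subseteq\ol M$; see \cite[\S3]{GM19}.

\begin{lemma}\label{push}
For each compact $C\subseteq M$ there is a homotopy $F:\ol M\times I\to\ol M$ such that $F_0=\mathrm{id}$, $F$ is stationary on a neighborhood of $C$, each $F_s$ carries $\ol M-C$ into itself, and $F_s(\ol M)\subseteq M$ for $s>0$.
\end{lemma}

\begin{proof}
Let $C'$ be a compact neighborhood of $C$ in $M$. By compactness there is $\varepsilon>0$ such that $H_s(\ol M-\operatorname{int}C')$ misses $C$ for $s\leq\varepsilon$. Choose a continuous $\mu:\ol M\to[0,\varepsilon]$ that vanishes on $C'$ and is positive on $Z$. Put $F_s(y)=H_{s\mu(y)}(y)$.
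\end{proof}

\subsection{Ends and the Chapman--Siebenmann conditions}
Let $M$ be a one-ended open manifold. Choose an exhaustion by compact sets $C_i\subseteq\operatorname{int}C_{i+1}$ with connected complements $U_i=M-C_i$. The \emph{fundamental group at infinity} is the pro-isomorphism class of the sequence $\pi_1U_0\leftarrow\pi_1U_1\leftarrow\cdots$, based along a proper ray.

Suppose that the $C_i$ are smooth codimension zero submanifolds. Put $N_i=M-\operatorname{int}C_i$ and $W_i=C_i-\operatorname{int}C_{i-1}$. The manifold is \emph{inward tame} if each $N_i$ is finitely dominated. In that case $\sigma_\infty(M)$ is the element of $\varprojlim\wt K_0(\Z\pi_1N_i)$ given by the Wall obstructions of the $N_i$. When it vanishes, there is a further obstruction $\tau_\infty(M)\in\varprojlim^1\mathrm{Wh}(\pi_1N_i)$. The theorem of \cite{CS76} says that $M\times Q$ is $\cZ$-compactifiable if and only if $M$ is inward tame and both obstructions vanish.

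We call $M$ \emph{pseudo-collarable} \cite{Gui00} if the $C_i$ can be chosen so that each $\partial N_i\hookrightarrow N_i$ is a homotopy equivalence. Then $M$ is inward tame and $\sigma_\infty(M)=0$. In this case $\tau_\infty(M)$ is represented by the torsions of the inclusions $\partial C_{i-1}\hookrightarrow W_i$. See \cite{Gui16} for these facts.

\subsection{Heights in $B$-covers}\label{s:height}
Let $P$ be a finite complex obtained by joining presentation complexes for $B_1$ and $B_2$ with an edge. Collapsing the lifts of those two complexes in the universal cover $\wt P$ gives the Bass--Serre tree $T$, whose edges we give length $1$. Let $v_0$ be the vertex fixed by $B_1$. Two facts will be used:
\begin{itemize}
\item $d(t^mv_0,v_0)=2|m|$ for all $m\in\Z$;
\item the preimage in $\wt P$ of a closed ball of integer radius about $v_0$ is simply connected, since it is a tree of simply connected spaces.
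\end{itemize}

A \emph{$B$-cover} is a regular cover with group $B$, not necessarily connected. Every $B$-cover of a complex or an ANR has an equivariant map to $T$, obtained from a classifying map. Once such a map is chosen, the \emph{height} of a point is the distance from its image to $v_0$. For a subset $A$ of the cover, $A(R)$ denotes the set of points of $A$ of height less than $R$.

On a $B$-cover of a compact space, any two equivariant maps to $T$ are a bounded distance apart, because the distance between them descends to a continuous function on the base. Hence:
\begin{equation}\label{bdd}
\parbox{0.82\textwidth}{\emph{Equivariant lifts of maps and homotopies with compact domain change heights by a bounded amount.}}
\end{equation}
Likewise, a $\Z B$-linear map from the cellular chains of a $B$-cover of a finite complex to the cellular or singular chains of another $B$-cover raises the heights of supports by a bounded amount. This need only be checked on a finite basis.

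\section{A family of semidirect products}\label{s:groups}

For a group $\pi$ and $u\in\pi$, write
\[
\pi(u)=\langle\pi,x\mid x=[uxu^{-1},x]\rangle ,
\]
with the projection $\pi(u)\to\pi$ that kills $x$. Thus $G_k=B(t^k)$. The kernel of $B*\langle x\rangle\to B$ is free on the elements $x_g=gxg^{-1}$, so $G_k=J_k\rtimes B$ with
\[
J_k=\langle x_g\ (g\in B)\mid x_g=[x_{gt^k},x_g]\ (g\in B)\rangle .
\]
The next lemma measures how slowly one descends the derived series of $J_k$.

\begin{lemma}\label{level}
There is a conjugation-invariant function $\lambda:J_k\to\{-1,0,1,\dots\}$, called the \emph{level}, with these properties.
\begin{enumerate}
\item $\lambda(x_g)=m$ if $g=t^{km}$ with $m\geq0$, and $\lambda(x_g)=-1$ for all other $g$.
\item For each $m\geq-1$, the set $\{\lambda\leq m\}$ is a subgroup.
\item If $m\geq0$, a product of commutators of elements of level at most $m$ has level at most $m-1$.
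\end{enumerate}
\end{lemma}

\begin{proof}
Let $\R^\infty$ be the set of finitely supported real sequences $a=(a_0,a_1,\dots)$. Let $S_m$ be the group of permutations of $\R^\infty$ of the form
\[
a_j\mapsto a_j+\varphi_j(a_{j+1},a_{j+2},\dots)\quad(j\leq m),\qquad a_j\mapsto a_j\quad(j>m),
\]
where the $\varphi_j$ are arbitrary functions. Put $S_{-1}=1$ and $S=\bigcup_mS_m$. The subgroup $S_m$ is the kernel of the action of $S$ on the tails $(a_{m+1},a_{m+2},\dots)$, so it is normal. The top functions $\varphi_m$ add under composition in $S_m$, so $S_m/S_{m-1}$ is abelian.

Define positive functions $f_j$ on $\R^\infty$ by downward recursion. Set $f_j(a)=1$ if $a_l=0$ for all $l>j$, and require
\[
f_j(a)=2^{-a_{j+1}/f_{j+1}(a)}\qquad\text{for all }j\geq0 .
\]
These rules are consistent, and $f_j(a)$ depends only on the $a_l$ with $l>j$. Let $s_j\in S_j-S_{j-1}$ add $f_j(a)$ to the $j$-th coordinate and fix the others. Since $s_{j+1}^{-1}$ lowers $a_{j+1}$ by $f_{j+1}(a)$, we have $f_j\circ s_{j+1}^{-1}=2f_j$. Therefore $s_{j+1}s_js_{j+1}^{-1}=s_j^2$, that is, $[s_{j+1},s_j]=s_j$.

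Send $x_{t^{km}}$ to $s_m$ for $m\geq0$, and send all other generators to $1$. The relation indexed by $g=t^{km}$ with $m\geq0$ has just been checked. Every other relation holds because $x_g\mapsto1$. So we have a homomorphism $J_k\to S$. Let $\lambda(w)$ be the least $m\geq-1$ such that the image of $w$ lies in $S_m$.
\end{proof}

\section{One-sided $s$-cobordisms}\label{s:cob}

\begin{proposition}\label{cob}
Let $\Sigma$ be a closed connected oriented smooth $(n-1)$-manifold with $n\geq4$, and let $u\in\pi=\pi_1\Sigma$. There is a compact oriented smooth cobordism $(W;\Sigma,\Sigma')$ such that:
\begin{enumerate}
\item $\Sigma\hookrightarrow W$ is a simple homotopy equivalence;
\item $\Sigma'$ is connected, and $\pi_1\Sigma'\to\pi_1W=\pi$ factors as a surjection onto $\pi(u)$ followed by the projection $\pi(u)\to\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K$ be an unknotted $(n-3)$-sphere in a coordinate ball of $\Sigma$, bounding a standard $(n-2)$-ball $\Delta$. Then $\pi_1(\Sigma-K)=\pi*\langle x\rangle$, where $x$ is represented by a small meridian circle $c_0$. Put
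\[
\omega=[uxu^{-1},x]^{-1},\qquad r=\omega x,
\]
so that $r$ is the defining relator of $\pi(u)$. Below we choose a circle $c\subseteq\Sigma-K$ that represents $r$ and bounds an embedded disk $D$ in $\Sigma$.

Given $c$, regard $K$ and $D$ as lying in $\Sigma\times\{1\}$. Push the interior of $D$ into $\Sigma\times I$ and remove an open tubular neighborhood of the resulting disk. The remaining manifold $W_0$ is $\Sigma\times I$ with a trivially attached $(n-3)$-handle. Form $W$ by attaching an $(n-2)$-handle to $W_0$ along $K$, with the standard framing. The new boundary component $\Sigma'$ is connected, and it is the result of surgery on $K$ and $c$. We now choose $c$ and prove (1).

\medskip\noindent\textsc{Case 1.} $n\geq5$.

Let $c$ be any embedded circle representing $r$. It is null-homotopic in $\Sigma$ and $\dim\Sigma\geq4$, so it bounds an embedded disk. Neither handle changes the fundamental group. The chain complex of $(W,\Sigma)$ over $\Z\pi$ has the form $\Z\pi\to\Z\pi$, and its differential is the equivariant intersection number of $K$ with $D$.

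The coefficients of that intersection number are linking numbers, in $\wt\Sigma$, of the lifts of $K$ with a lift $\wt c$ of $c$. Up to a common sign, they equal the intersection numbers of $\wt c$ with the lifts of $\Delta$. These depend only on the class of $r$ in the abelianization of the normal closure of $x$, where $r$ and $x$ agree. So the differential is multiplication by $\pm g$ for some $g\in\pi$. This proves (1).

\medskip\noindent\textsc{Case 2.} $n=4$.

Start with the Hopf link $K\cup c_0$. Join a point of $c_0$ to $K$ by two arcs, otherwise disjoint from each other and from the link, so that the corresponding based meridians of $K$ are $uxu^{-1}$ and $x$. A regular neighborhood $E$ of the two arcs is a $3$-ball meeting the link in a trivial three-strand tangle. Number the strands so that $1$ and $2$ belong to $K$.

The element $\omega$ is represented by a commutator in the free group $\pi_1(E-K)$. Replace the tangle by the pure braid in which strands $1$ and $2$ stay straight while strand $3$ travels around them along that commutator. This leaves $K$ unchanged and turns $c_0$ into a circle $c$ representing $r$.

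The pure braid group on three strands has standard generators $A_{12},A_{13},A_{23}$, and $A_{12}A_{13}A_{23}$ is central. Killing $A_{12}$ therefore gives an abelian group. So our braid is a product of conjugates of $A_{12}^{\pm1}$, each of which can be removed by changing a crossing between strands $1$ and $2$. Thus $K\cup c$ is converted to the Hopf link by isotopy and by crossing changes of $K$ with itself. It follows that $c$ bounds an embedded disk $D$, and that $K$ is homotopic in $\Sigma-c$ to a meridian of $c$.

Now $W_0$ collapses to $\Sigma\vee S^1$, with a meridian of $c$ corresponding to $S^1$. The $2$-handle is attached along a loop homotopic to that circle. Hence $(W,\Sigma)$ has the simple homotopy type of $(\Sigma\vee D^2,\Sigma)$, which proves (1).

\medskip
We turn to (2). If $n\geq5$, surgery on $K$ does not change the fundamental group of its complement, and surgery on $c$ kills $r$. So $\pi_1\Sigma'=\pi(u)$. If $n=4$, then $\pi_1\Sigma'$ is $\pi_1(\Sigma-K-c)$ modulo the two framed longitudes. Under the surjection $\pi_1(\Sigma-K-c)\to\pi_1(\Sigma-K)$, these map to $1$ and to a conjugate of $r$. So $\pi_1\Sigma'$ maps onto $\pi(u)$.

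Finally, the projection $W_0\to\Sigma$ extends over the last handle to a retraction $W\to\Sigma$. On the exterior of $K\cup c$, which carries $\pi_1\Sigma'$, this retraction is the inclusion into $\Sigma$. So the induced map to $\pi$ is the one that kills $x$.
\end{proof}

\section{Controlled duality near a $\cZ$-boundary}\label{s:dual}

The following lemma is where the manifold hypothesis is used.

\begin{lemma}\label{dual}
Let $Y$ be an oriented $n$-manifold without boundary, and let $F:Y\times I\to Y$ be a homotopy with $F_0=\mathrm{id}$. Let $A\subseteq A'$ be closed subsets of $Y$, and let $O\subseteq O'$ be open subsets. Suppose that:
\begin{enumerate}
\item $F|_{A\times I}$ is proper and has image in $A'$;
\item $F_1(A)\cap O=\varnothing$;
\item every point of $A$ whose track meets $O$ lies in $O'$.
\end{enumerate}
Then $H_q(O,O-A')\to H_q(O',O'-A)$ is zero for all $q$. In particular, a cycle in $O-A'$ that bounds in $O$ also bounds in $O'-A$.
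\end{lemma}

\begin{proof}
Poincar\'e--Alexander duality \cite[VIII.7]{Dol} identifies $H_q(O,O-A')$ with the compactly supported \v Cech cohomology group $\check H_c^{n-q}(O\cap A')$. Under duality, our map becomes restriction to $O\cap A$ followed by extension by zero to $O'\cap A$. It is therefore induced by the map of one-point compactifications
\[
\Phi_0:(O'\cap A)^+\to(O\cap A')^+
\]
that is the identity on $O\cap A$ and sends all other points to $\infty$.

Define $\Phi_s(a)=F_s(a)$ when $F_s(a)\in O$, and $\Phi_s(a)=\infty$ otherwise. By (3), the set $\{(a,s)\in A\times I:F_s(a)\in O\}$ is an open subset of $(O'\cap A)\times I$. By (1), $F$ maps this set properly to $O\cap A'$. So $\Phi$ is a continuous based homotopy on $(O'\cap A)^+$. By (2), $\Phi_1$ is constant. Hence $\Phi_0$ induces zero on reduced cohomology. The last assertion follows by applying the boundary map.
\end{proof}

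For the rest of this section, $M$ is a one-ended oriented open manifold with a $\cZ$-compactification $\ol M=M\sqcup Z$. The sets $C_i$ and $U_i$ are as in Section \ref{s:back}. The sets $\ol U_i:=U_i\cup Z=\ol M-C_i$ form a basis of open neighborhoods of $Z$.

\subsection{Loops in the boundary}
The first assertion below is known in various forms \cite{Bes96,AG99}. We include a proof.

\begin{proposition}\label{lc}
The boundary $Z$ is locally connected. Consequently, for each $i$ there is $j\geq i$ such that every loop in $U_j$ is freely homotopic in $\ol U_i$ to a loop in $Z$.
\end{proposition}

\begin{proof}
Fix a metric on $\ol M$, a point $z\in Z$ and $\varepsilon>0$. Let $F$ be an initial portion of the homotopy $H$, reparametrized by $I$, whose tracks have diameter less than $\varepsilon/2$. Choose a connected open neighborhood $\Omega$ of $z$ that lies in the $\varepsilon/2$-ball about $z$ and misses the compact set $F_1(\ol M)\subseteq M$. Then $O=\Omega\cap M$ is path connected. Let $O'$ be the intersection of $M$ with the open $\varepsilon$-ball about $z$.

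Given $i$, choose $j$ with $F(C_i\times I)\subseteq C_j$. Apply Lemma \ref{dual} with $Y=M$, $A=C_i$ and $A'=C_j$. It shows that any two points of $O-C_j$ are joined by a path in $O'-C_i$.

Now let $z'\in\Omega\cap Z$. Choose such paths, for $i\to\infty$, with endpoints converging to $z$ and $z'$. A subsequence of their images converges in the Hausdorff metric to a continuum in $Z$. This continuum contains $z$ and $z'$ and lies in the closed $\varepsilon$-ball about $z$. So each point of $Z$ has arbitrarily small connected neighborhoods in $Z$, and $Z$ is locally connected.

A locally connected compact metric space is uniformly locally path connected. Thus a loop sufficiently close to $Z$ can be approximated by a loop in $Z$: subdivide it finely, move the vertices to nearby points of $Z$, and join consecutive vertices by small paths in $Z$. Sufficiently close maps into the compact ANR $\ol M$ are homotopic by a small homotopy, which in this case stays in $\ol U_i$.
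\end{proof}

\subsection{A uniform rate of filling}
Suppose that a homomorphism $\pi_1U_0\to B$ is given. Since $\pi_1U_0=\pi_1\ol U_0$, it defines a $B$-cover $\ol Y\to\ol U_0$. Fix an equivariant map $\ol Y\to T$, and hence a height function. Let $Y_i$ and $\ol Y_i$ be the preimages of $U_i$ and $\ol U_i$. Then $Y=Y_0$ is an oriented manifold. We assume:
\begin{equation}\label{P1}
\text{each $Y_i$ is connected, and each $H_1(Y_{i+1})\to H_1(Y_i)$ is zero.}
\end{equation}

We first bound fillings at one fixed depth in the end.

\begin{lemma}\label{fixed}
For each $b$ there is $\ell'>0$ such that, for all $R>0$, every $1$-cycle in $Y_{b+2}(R)$ bounds in $Y_b(R+\ell')$.
\end{lemma}

\begin{proof}
The set $\ol U_{b+2}$ has compact closure in $\ol U_{b+1}$. Lemma \ref{push}, with $C=C_{b+1}$, pushes this closure into a compact subset of $U_{b+1}$. Since $U_{b+1}$ has the homotopy type of a simplicial complex, the inclusion of that compact subset factors up to homotopy through a map $X\to U_{b+1}$, with $X$ a finite simplicial complex. Let $\wt X$ be the induced $B$-cover, and let $\iota$ be the induced map from its simplicial chains to the singular chains of $Y_{b+1}$. By \eqref{bdd}, there is a constant $c$ such that each $1$-cycle in $Y_{b+2}(R)$ is homologous in $Y_{b+1}(R+c)$ to $\iota z$ for some simplicial $1$-cycle $z$ in $\wt X(R+c)$.

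Write $\mathsf C_*$ for cellular chains and $\mathsf S_*$ for singular chains. The modules $\mathsf C_q(\wt X)$ and $\mathsf C_q(\wt P)$ are finitely generated and free over $\Z B$. As $\wt P$ and $Y_{b+1}$ are connected, there are augmentation-preserving $\Z B$-chain maps
\[
\alpha:\mathsf C_{\leq1}(\wt X)\to\mathsf C_{\leq1}(\wt P),\qquad
\beta:\mathsf C_{\leq1}(\wt P)\to\mathsf S_{\leq1}(Y_{b+1}),
\]
and a $\Z B$-linear map $\eta_0:\mathsf C_0(\wt X)\to\mathsf S_1(Y_{b+1})$ with $\partial\eta_0=\iota-\beta\alpha$. By \eqref{P1}, $1$-cycles in $Y_{b+1}$ bound in $Y_b$. So there are also $\Z B$-linear maps
\[
\beta:\mathsf C_2(\wt P)\to\mathsf S_2(Y_b),\qquad\eta_1:\mathsf C_1(\wt X)\to\mathsf S_2(Y_b)
\]
with $\partial\beta=\beta\partial$ and $\partial\eta_1=\iota-\beta\alpha-\eta_0\partial$. All these maps raise heights by a bounded amount.

The cycle $\alpha z$ lies over a ball about $v_0$ whose radius is an integer exceeding $R$ by a bounded amount. The preimage of that ball in $\wt P$ is simply connected, so $\alpha z=\partial w$ with $w$ in this preimage. Then $\iota z=\partial(\beta w+\eta_1z)$, and this filling exceeds height $R$ by an amount bounded independently of $z$ and $R$.
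\end{proof}

Duality now moves these fillings arbitrarily far out in the end, at a cost that does not depend on how far.

\begin{proposition}\label{rate}
There is $L>0$ with the following property. For every $i$ there is $j\geq i$ such that, for all $R>0$, every $1$-cycle in $Y_j(R)$ bounds in $Y_i(R+L)$.
\end{proposition}

\begin{proof}
Take $F$ from Lemma \ref{push} with $C=C_0$, and choose $b$ with $F_1(\ol M)\subseteq C_b$. Lift $F|_{\ol U_0\times I}$ to a homotopy $\wt F$ of $\ol Y$ starting at the identity. It preserves $Y$. The points moved by $F$ lie in a compact subset of $\ol U_0$, so by \eqref{bdd} there is $\ell$ such that height varies by at most $\ell$ along each track of $\wt F$. Let $\ell'$ be given by Lemma \ref{fixed} for this $b$, and put $L=\ell+\ell'$.

Given $i$, choose $j\geq\max\{i,b+2\}$ with $F(C_i\times I)\subseteq C_j$. We apply Lemma \ref{dual} to $\wt F$ on $Y$, with
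\[
A=Y-Y_i,\qquad A'=Y-Y_j,\qquad O=Y_b(R+\ell'),\qquad O'=Y(R+L).
\]
The choice of $j$ gives $\wt F(A\times I)\subseteq A'$. This map is proper, because $\wt F$ is equivariant and is stationary on $A$ except over a compact subset of $U_0$. Hypothesis (2) holds because $\wt F_1(A)$ lies over $C_b$. Hypothesis (3) holds by the choice of $\ell$.

A $1$-cycle in $Y_j(R)$ lies in $O-A'$ and bounds in $O$, by Lemma \ref{fixed}. It therefore bounds in $O'-A=Y_i(R+L)$.
\end{proof}

\section{Proofs of Theorems \ref{A} and \ref{B}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{B}]
Suppose that $M$ is as in the theorem and has a $\cZ$-compactification. After passing to a subsequence of the $U_i$, the pro-isomorphism gives indices $n_0<n_1<\cdots$ and homomorphisms
\[
\pi_1U_{i+1}\to\Pi_{n_{i+1}}\to\pi_1U_i\to\Pi_{n_i},
\]
in which each composite of two consecutive arrows is a bonding map. The bonding maps of $(\Pi_i)$ are onto, so each $\pi_1U_i\to\Pi_{n_i}$ is onto.

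Use $\pi_1U_0\to\Pi_{n_0}\to B$ to define the covers $Y_i$. They are connected. The map $\pi_1Y_{i+1}\to\pi_1Y_i$ factors through the perfect group $\ker(\Pi_{n_{i+1}}\to B)$. So \eqref{P1} holds. Let $L$ be the constant of Proposition \ref{rate}.

Now choose $k$ as in Definition \ref{slow} with $2k>L$. For some index $a$ we obtain a homomorphism
\[
\rho:\pi_1\ol U_a=\pi_1U_a\to G_k
\]
that lifts the map to $B$ and is onto when restricted to $\pi_1U_j$, for every $j\geq a$. It carries $\pi_1\ol Y_a$ into $J_k$. By Lemma \ref{level}, each free loop in $\ol Y_a$ has a well-defined level. For $j>a$, let $m_j(R)$ be the supremum of the levels of loops in $Y_j(R)$, taken to be $-1$ if that set is empty. Put
\[
m(R)=\inf_{j>a}m_j(R).
\]

\medskip\noindent\textsc{Claim 1.} \emph{There is a constant $D$ such that $m_j(R)\leq(R+D)/2k$ for all $j>a$ and $R>0$.}

Build a $K(G_k,1)$ complex $X_k$ whose $2$-skeleton consists of $P$, a circle for $x$, and a $2$-cell for the relator. Realize $\rho$ by a map $\ol U_a\to X_k$. The closure of $\ol U_{a+1}$ in $\ol U_a$ is compact. On it, our map is homotopic to a map into a finite subcomplex.

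The $1$-skeleton of the $B$-cover of $X_k$ is that of $\wt P$ together with one circle, representing $x_g$, for each $g\in B$. That circle lies at bounded distance in $T$ from $gv_0$. By \eqref{bdd} and cellular approximation, the image of a loop in $Y_{a+1}(R)$ is freely homotopic to an edge loop whose height exceeds $R$ by a bounded amount. Since $\wt P$ is simply connected, this edge loop represents a conjugate of a word in the $x_g$ with $d(gv_0,v_0)\leq R+D$, for a constant $D$.

Among these generators, those of nonnegative level have $g=t^{kp}$ with $0\leq2kp\leq R+D$, and have level $p$. The claim follows from Lemma \ref{level}(2).

\medskip\noindent\textsc{Claim 2.} \emph{There is $R_0$ with $m(R_0)\geq0$.}

For every $j\geq a$, some loop in $U_j$ maps to $x$ under $\rho$. By Proposition \ref{lc}, we may take $j$ so large that this loop is homotopic in $\ol U_a$ to a loop in $Z$. Lifting, we obtain a loop $\gamma$ of level $0$ in $\ol Y_a$ that lies over $Z$.

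Lift the homotopy of Lemma \ref{push} for $C=C_a$, and let $\gamma_s$ be the resulting deformation of $\gamma$. By compactness, all the $\gamma_s$ have height less than some $R_0$. For any given $j>a$, the loop $\gamma_s$ lies in $Y_j$ when $s>0$ is small. It has level $0$, so $m_j(R_0)\geq0$.

\medskip\noindent\textsc{Claim 3.} \emph{If $m(R)\geq0$, then $m(R+L)\geq m(R)+1$.}

Let $i>a$, and take $j\geq i$ from Proposition \ref{rate}. There is a loop in $Y_j(R)$ of level at least $m(R)$. It is null-homologous in $Y_i(R+L)$, so it is a product of commutators of loops in that set. Those loops have level at most $m_i(R+L)$, which is finite by Claim 1. It is also nonnegative, since the set contains our loop. Lemma \ref{level}(3) gives $m(R)\leq m_i(R+L)-1$. Now take the infimum over $i$.

\medskip
Combining the claims, we find that for every positive integer $p$,
\[
p\leq m(R_0+pL)\leq\frac{R_0+pL+D}{2k}.
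\]
Letting $p\to\infty$ gives $2k\leq L$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $V$ be a compact connected orientable smooth $n$-manifold with connected nonempty boundary. For the contractible case, take $V$ to be a ball. For every $n\geq4$ there is a compact contractible smooth $n$-manifold $V'$ whose boundary is not simply connected \cite{Maz61,New48}. Let $C_0$ be the boundary connected sum of $V$ and two copies of $V'$. Then $C_0\simeq V$, and $\Sigma_0=\partial C_0$ has fundamental group $B=B_1*B_2$ with both factors nontrivial. Choose $t=b_1b_2$ as before.

Suppose that $C_{k-1}$ has been constructed, with connected boundary $\Sigma_{k-1}$, together with a surjection from $\Pi_{k-1}=\pi_1\Sigma_{k-1}$ to $B$. Choose $u_k\in\Pi_{k-1}$ mapping to $t^k$. Let $(W_k;\Sigma_{k-1},\Sigma_k)$ be the cobordism given by Proposition \ref{cob} for $u_k$, and put $C_k=C_{k-1}\cup W_k$. We have surjections
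\[
\Pi_k\to\Pi_{k-1}(u_k)\to\Pi_{k-1},\qquad\Pi_{k-1}(u_k)\to B(t^k)=G_k,
\]
all compatible with the maps to $B$. Let $M=\bigcup_kC_k$. It is a one-ended oriented smooth open $n$-manifold.

Each $W_k$ deformation retracts onto $\Sigma_{k-1}$. So $C_0\hookrightarrow M$ is a homotopy equivalence, and so is $\Sigma_k\hookrightarrow N_k=M-\operatorname{int}C_k$ for every $k$. This proves (1). The inclusions $\Sigma_{k-1}\hookrightarrow W_k$ have zero torsion, which gives (2).

The fundamental group at infinity of $M$ is represented by $\Pi_0\leftarrow\Pi_1\leftarrow\cdots$. To see that this sequence is slowly perfect, it remains to check that $\ker(\Pi_k\to B)$ is perfect. Put $W=W_1\cup\dots\cup W_k$. Since $W$ deformation retracts onto $\Sigma_0$, Poincar\'e--Lefschetz duality gives $H_*(W,\Sigma_k;\Z B)=0$. Hence
\[
H_1\bigl(\ker(\Pi_k\to B)\bigr)=H_1(\Sigma_k;\Z B)\cong H_1(W;\Z B)\cong H_1(\wt\Sigma_0)=0 .
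\]
Theorem \ref{B} now gives (3).
\end{proof}

\section{Applications of the main theorems}

The stabilization theorem of Gu and Guilbault \cite{GG20} says that $M\times[0,1]$ is $\cZ$-compactifiable whenever $M$ has dimension at least $5$ and satisfies the Chapman--Siebenmann conditions. Theorem \ref{A} shows that the interval is needed.

\begin{corollary}\label{interval}
For every $n\geq5$ there is a contractible open $n$-manifold $M$ such that $M\times[0,1]$ is $\cZ$-compactifiable and $M$ is not.
\end{corollary}

\begin{remark}
There is no conflict between the two results. The homotopies that push $M\times[0,1]$ off its $\cZ$-boundary need not preserve $M\times\{0,1\}$, so Lemma \ref{dual} cannot be applied to them. Corollary \ref{interval} also bears on boundary swapping, which is a main tool of \cite{GHP,GM19}. Without a control hypothesis, a $\cZ$-boundary cannot be transferred even across the projection $M\times[0,1]\to M$.
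\end{remark}

Since Theorem \ref{B} sees only the fundamental group at infinity, changing the dimension or the manifold structure does not help.

\begin{corollary}
Let $M$ be one of the manifolds constructed in Section \ref{s:proof}. No orientable open manifold proper homotopy equivalent to $M$ is $\cZ$-compactifiable. In particular, none carries a proper CAT(0) metric inducing its topology.
\end{corollary}

Finally, we obtain a restriction on groups with $\cZ$-structures in the sense of \cite{Bes96}.

\begin{corollary}
Suppose that the fundamental group $\Gamma$ of a closed aspherical manifold of dimension at least $2$ admits a $\cZ$-structure. Then the fundamental group at infinity of $\Gamma$ is not pro-isomorphic to a slowly perfect sequence.
\end{corollary}

\begin{proof}
The universal cover is a one-ended orientable open manifold. By the Boundary Swapping Theorem \cite{Bes96,GM19}, any AR on which $\Gamma$ acts properly and cocompactly is $\cZ$-compactifiable. Apply Theorem \ref{B}.
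\end{proof}

\section{Further Questions}

We have not shown that any of our examples covers a closed manifold.

\begin{question}
Is there a closed aspherical manifold whose universal cover satisfies the Chapman--Siebenmann conditions and has slowly perfect fundamental group at infinity?
\end{question}

The fundamental group of such a manifold would have a weak $\cZ$-structure, on the product of the universal cover with $Q$, but no $\cZ$-structure.

Theorem \ref{B} supplies a new necessary condition for $\cZ$-compactifiability. We do not claim a sufficient one.

\begin{question}
Among open manifolds of dimension at least $6$ that satisfy the Chapman--Siebenmann conditions, is $\cZ$-compactifiability determined by the fundamental group at infinity?
\end{question}

\appendix
\section{Example: An end built from the Baumslag--Gersten group}

This appendix is informal and is not used in the proofs. It describes the variant in which $B=\Z=\langle t\rangle$ and the tree $T$ is a line.

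Start with $C_0=S^1\times D^{n-1}$. Then $G_1=\langle t,x\mid x=[txt^{-1},x]\rangle$ is the Baumslag--Gersten group, and $G_k$ is obtained from it by adjoining a $k$-th root of $t$ in the sense of \eqref{Gk}. Each $G_k$ is a semidirect product $J_k\rtimes\Z$, where
\[
J_k=\langle x_m\ (m\in\Z)\mid x_m=[x_{m+k},x_m]\rangle
\]
and $t$ shifts indices by one. Stacking the cobordisms of Proposition \ref{cob} gives an open manifold homotopy equivalent to a circle. With coefficients in $\Z[t^{\pm1}]$, its end has the homology of the end of $S^1\times\R^{n-1}$.

In the infinite cyclic cover, picture the loop $x_m$ at position $m$. The $k$-th cobordism supplies a punctured torus that is bounded by $x_0$ and reaches position $k$. The curves on that torus bound punctured tori reaching position $2k$, and so on. Moving the loops does not change this rate of $k$ positions per stage, as Claim 1 shows.

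A $\cZ$-boundary would supply a single homotopy pushing the whole end inward, with tracks of bounded length in the cover. Duality would turn that homotopy into surfaces advancing at most $L$ positions per stage, at every depth in the end. Any finite number of the cobordisms can be accommodated by taking $L$ large, but no $L$ accommodates all of them.

\end{document}
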